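\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem,parskip}
\usepackage[margin=2cm]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{props}[thm]{Properties}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\DeclareMathOperator{\gr}{gr}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Prime ideals in completed crossed products\\ over a noncommutative base ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let a compact $p$-adic Lie group $G$ act on a complete, discretely filtered simple artinian ring $Q$ of characteristic $p$. The completed crossed product $Q^+[[G]]$ is a skew power series ring when $G=\Z_p$. We prove a structure theorem for all of its prime ideals, for every $G$ and with no hypothesis on the residue ring of $Q$. After passing to an open subgroup, each prime is generated by the relations of a normal subgroup which is finite-dimensional over $Q$, together with central relations coming from an abelian section of $G$. We also give a control theorem over base rings of higher dimension, and construct an outer action of $\Z_p^2$ whose crossed product is not simple.
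\end{abstract}

\tableofcontents

\section*{Introduction}

\subsection*{Background}

Let $R$ be a complete filtered Noetherian ring with a continuous action of a compact $p$-adic Lie group $G$. The skew group ring has a natural completion $R[[G]]$. If $G=\Z_p$ is generated by an automorphism $\sigma$, this is the skew power series ring $R[[x;\sigma,\sigma-\mathrm{id}]]$. If $R$ is a field with trivial action, it is an Iwasawa algebra. The problem behind this paper is to describe the prime ideals of $R[[G]]$ in terms of $R$ and the subgroups of $G$. The discrete models are Roseblade's theorem for polycyclic group algebras \cite{Ro} and the theory of Lorenz and Passman for finite crossed products \cite{LP}.

Earlier work treats one difficulty at a time. Over a field, the problem is surveyed in \cite{AB}. Ardakov solved it for nilpotent $G$ \cite{A2}, and Jones studied abelian-by-procyclic groups \cite{J}. Over a noncommutative base, attention has centred on one variable, beginning with Letzter \cite{Le}. Jones and Woods \cite{JW1} completed the Goldie quotient ring of a prime base ring to a discretely filtered simple artinian ring $Q$, and deduced that a finite-index subring of $R[[x;\sigma,\delta]]$ is prime. In characteristic $p$ they later showed that the bounded series ring $Q^+[[x;\sigma,\sigma-\mathrm{id}]]$ is simple when no positive power of $\sigma$ is inner \cite[Theorem C]{JW2}, and that it is prime under a finiteness condition on $\gr Q$ \cite[Theorem B]{JW3}.

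Here we allow both the base $Q$ and the group $G$ to be arbitrary, and consider every prime ideal.

\subsection*{Results}

All rings are $\F_p$-algebras. As in \cite{JW2}, a simple artinian ring $Q$ is \emph{standard} if it is the quotient ring of $\O=M_s(D)$, where $D$ is a complete, possibly noncommutative, discrete valuation ring with uniformiser $\pi$. Given a continuous action of $G$ on $\O$ (Definition \ref{action}), we put $Q^+[[G]]=\O[[G]][\pi^{-1}]$. For an ideal $P$ and a closed subgroup $K$, we write $P_K$ for the intersection of $P$ with the crossed product of $K$.

\begin{lthm}\label{A}
Let $Q$ be standard, let $G$ be a compact $p$-adic Lie group acting continuously on $\O$, and let $P$ be a prime ideal of $Q^+[[G]]$. Then there exist an open normal uniform subgroup $U$, a prime $P'$ of $Q^+[[U]]$ with $P_U=\bigcap_{g\in G}gP'g^{-1}$, and closed normal subgroups $N\leq H$ of $U$ such that:
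\begin{enumerate}[label=(\alph*),noitemsep]
\item $H/N$ is torsion-free abelian;
\item $Q^+[[N]]/P'_N$ is a simple artinian ring of finite length over $Q$;
\item $P'$ is generated by $P'_N$ and finitely many elements of $Q^+[[H]]$ which are central in $Q^+[[H]]/P'_NQ^+[[H]]$.
\end{enumerate}
\end{lthm}

\textit{Remarks.}
\begin{enumerate}[label=(\roman*),noitemsep]
\item $P$ is one of the finitely many primes minimal over $P_UQ^+[[G]]$ \cite[Theorem 16.2]{Pa}. So $P'$ determines $P$ up to finitely many choices.
\item The residue ring of $D$ can be any division ring of characteristic $p$. In particular $\gr Q$ need not be finite over its centre.
\item The theorem reduces the description of primes to commutative algebra: the ideal $P'_H/P'_NQ^+[[H]]$ is generated by a $U$-invariant prime of a commutative ring. We do not claim that $H/N$ is central in $U/N$, and the proof does not work in characteristic $0$.
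\end{enumerate}

\begin{cor*}
Let $\mathfrak g$ be the Lie algebra of $G$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item If $\mathfrak g$ is simple, then $Q^+[[G]]/P$ has finite length over $Q$ for every non-minimal prime $P$.
\item If $\mathfrak g$ is semisimple and no element of infinite order acts on $Q$ as an inner automorphism, then $Q^+[[V]]$ is a simple ring for some open subgroup $V$.
\end{enumerate}
\end{cor*}

For base rings of higher dimension we prove a weaker statement. Hypothesis (H) of \S\ref{crossed} holds, for example, when $R$ is complete and positively filtered, and $\gr R$ is commutative Noetherian with artinian degree zero part. Here $\dim$ denotes the degree of the Hilbert--Samuel function, and $[H,H]$ the closed commutator subgroup.

\begin{lthm}\label{B}
Let $R$ satisfy (H), let $G$ act continuously on $R$, and let $P$ be a prime ideal of $R[[G]]$. Then there exist an open normal uniform subgroup $U$, a prime $P'$ of $R[[U]]$ with $P_U=\bigcap_{g\in G}gP'g^{-1}$, and a closed normal subgroup $H$ of $U$ such that $P'=P'_HR[[U]]$ and
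\[
\dim R[[G]]/P\;\leq\;\dim R/(P\cap R)+\dim G-\dim[H,H].
\]
In particular, if $\mathfrak g$ is simple, then either $P$ is minimal over $(P\cap R)R[[G]]$ or $\dim R[[G]]/P\leq\dim R/(P\cap R)$.
\end{lthm}

An ordinary crossed product of a simple ring by an outer action is simple, and \cite[Theorem C]{JW2} says the same of $Q^+[[\Z_p]]$. One might therefore expect the subgroup $H$ in Theorem \ref{A} to act by inner automorphisms. This is false, and part (b) of the Corollary needs its hypothesis on $\mathfrak g$.

\begin{lthm}\label{C}
There is a complete discretely valued division ring $Q$ with commutative graded ring, and a continuous action of $G=\Z_p^2$ in which every non-identity element is outer, such that $Q^+[[G]]$ is not simple.
\end{lthm}

The proof of Theorem \ref{A} studies the Goldie quotient rings $B_0\supseteq B_1\supseteq\cdots$ obtained by restricting a prime to the subgroups $G^{p^n}$. This chain behaves like the chain of $p^n$-th powers in a function field. The theory of finite crossed products gives a controlling subgroup $H$ with $[H,H]\subseteq\bigcap_nB_n$. A noncommutative Jacobian criterion then bounds the degrees $[B_n:B_{n+1}]$ from below, and a comparison of multiplicities shows that $[H,H]$ generates a finite extension of $Q$. Descent from $G$ to $G^p$ by means of derivations was used for Iwasawa algebras by Ardakov, Wei and Zhang \cite{AWZ}. Other borrowed ideas are credited where they occur.

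\subsection*{Applications}

In \S\ref{apps} we apply the results to:
\begin{enumerate}[noitemsep]
\item $p$-adic Lie groups normalising a closed subring of a valued division ring;
\item crossed products over Iwasawa algebras, where the bound of Theorem \ref{B} is attained.
\end{enumerate}

\subsection*{Structure of the paper}

We set up the rings in \S\ref{prelim}, and reduce to primes which remain prime on passing to normal subgroups. In \S\ref{control} we construct $H$ and prove Theorem \ref{B}. In \S\ref{finite} we show that $[H,H]$ generates a finite extension of $Q$. In \S\ref{central} we construct the central generators and prove Theorems \ref{A} and \ref{C}.

\section{Preliminaries}\label{prelim}

Modules are left modules, and $\ell$ denotes length over the coefficient ring.

\subsection{Completed crossed products}\label{crossed}

Let $R$ carry a complete separated filtration $w:R\to\mathbb N\cup\{\infty\}$, with level sets $F_mR$. We assume:

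\begin{quote}
(H) $R/F_1R$ is artinian, and $\gr R$ is generated over it by finitely many homogeneous normal elements of positive degree.
\end{quote}

Then $\gr R$ is Noetherian. Hypothesis (H) passes to factor rings, and holds for $\O$ with its $\pi$-adic filtration.

\begin{defn}\label{action}
An action of $G$ on $R$ by filtration-preserving automorphisms is \emph{continuous} if each $R/F_mR$ is fixed pointwise by an open subgroup. In this case
\[
S_G=R[[G]]=\varprojlim\,(R/F_mR)*(G/V)
\]
is the limit of skew group rings, over pairs $(m,V)$ with $V$ open, normal and acting trivially on $R/F_mR$. We call $G$ \emph{small} if it is uniform and acts trivially on $\gr R$.
\end{defn}

By (H), $G$ has a small open normal subgroup. If $K\leq G$ is closed, then $S_K$ is a closed subring of $S_G$. If $V$ is open and normal, then $S_G=S_V*(G/V)$, and each $x\in S_G$ is the sum of its \emph{components} $x_C$, indexed by the cosets $C$ of $V$. Every continuous map $G\to G$ induces a continuous left $R$-linear map $S_G\to S_G$, and uniform convergence of the former gives pointwise convergence of the latter.

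Suppose $G$ is small, with ordered basis $g_1,\dots,g_r$. Put $G_n=G^{p^n}$ and $b_i=g_i-1$, and let $\omega$ be the augmentation ideal of $\Omega=\F_p[[G]]$. Then $\Omega=\prod_\alpha\F_pb^\alpha$, and its $\omega$-adic graded ring is $\F_p[X_1,\dots,X_r]$ \cite[Theorem 7.24]{DDMS}. Hence $S_G=\prod_\alpha Rb^\alpha$. Set
\[
W_m=\Big\{\sum a_\alpha b^\alpha:\ 2w(a_\alpha)+|\alpha|\geq m\text{ for all }\alpha\Big\}.
\]
For $a\in R$ we have $b_ia-ab_i=(g_i(a)-a)g_i\in W_{2w(a)+2}$. So $W$ is a complete ring filtration, and
\[
\gr_WS_G=(\gr R)[X_1,\dots,X_r]
\]
with the $X_i$ central. Thus $W$ is Zariskian: $S_G$ is Noetherian, its one-sided ideals are closed, and good filtrations induce good filtrations on submodules \cite[Chapter II, \S2]{LVO}. The first two properties follow for all $G$.

For a finitely generated $S_G$-module $M$, let $\dim M$ be the degree of growth of $\ell(M/J(S_G)^mM)$ in $m$, with $\dim0=-1$.

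\begin{props}\label{dim}
$ $
\begin{enumerate}[label=(\roman*),noitemsep]
\item Restriction to an open normal subgroup does not change $\dim M$.
\item If $G$ is small and $\dim M=d\geq0$, then $\ell(M/W_mM)=cm^d+O(m^{d-1})$ with $c>0$. The coefficient of $m^d$ is additive on exact sequences of modules of dimension at most $d$.
\item $\dim S_G=\dim R+\dim G$. If $a$ is a regular element of a non-zero factor ring $A$ of $S_G$, then $\dim A/Aa<\dim A$.
\end{enumerate}
\end{props}

Indeed, the filtrations involved are all equivalent up to a linear change of index. The usual proof of the Hilbert--Serre theorem applies to graded modules over $\gr_WS_G$, with normal generators in place of central ones.

\subsection{Standard rings}

We call $\O=M_s(D)$ a \emph{standard order}, and write $\kappa=\O/\pi\O$.

\begin{lem}\label{lattice}
Let $L$ be an $\O$-submodule of a $Q$-module of finite length. If $\bigcap_j\pi^jL=0$, then $L$ is finitely generated.
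\end{lem}

\begin{proof}
Every finitely generated submodule $L'$ has $\ell(L'/\pi L')=\ell(QL')\leq\ell(QL)$, so $L/\pi L$ has finite length. As $\O$ is complete and $L$ is separated, lifts of generators of $L/\pi L$ generate $L$.
\end{proof}

The next lemma follows Ardakov's construction of maximal orders \cite[\S3]{A2}. We give the proof because our graded rings need not be commutative.

\begin{lem}\label{maximal}
Let $\O'\supseteq\O$ be a prime ring, finitely generated over $\O$ on each side, in which $\pi$ is regular and normal. Then $Q'=\O'[\pi^{-1}]$ contains a standard order $\Lambda$ with $\O'\subseteq\Lambda\subseteq\pi^{-a}\O'$ and $\pi^{2a+1}\in J(\Lambda)$ for some $a$.
\end{lem}

\begin{proof}
The ring $Q'$ is simple artinian. A left ideal $I$ of $Q'$ with $I\O'\subseteq I$ satisfies $I\pi=I$, by length, and so equals $0$ or $Q'$.

Call a subring \emph{bounded} if it lies between $\O'$ and some $\pi^{-a}\O'$. Let $L$ be the union of a chain of bounded subrings. Then $\pi^{-1}\notin L$, so $\bigcap_j\pi^jL=0$ by the previous paragraph, and $L$ is bounded by Lemma \ref{lattice}. Hence there is a maximal bounded subring $\Lambda\subseteq\pi^{-a}\O'$. It is complete with respect to the ideal $\Lambda\pi^{2a+1}\Lambda\subseteq\pi\O'$, which has artinian quotient. So $\pi^{2a+1}\in J(\Lambda)$, and idempotents lift modulo $J(\Lambda)$.

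A non-zero ideal $I$ of $\Lambda$ has $Q'I=Q'$, so contains a power of $\pi$. The rings $\{x:xI\subseteq I\}$ and $\{x:Ix\subseteq I\}$ are therefore bounded, and equal $\Lambda$.

Let $\mathfrak p$ be the annihilator of a simple submodule of $\Lambda\pi^{-1}/\Lambda$, a maximal ideal. Then
\[
\mathfrak p^*=\{x:\mathfrak px\subseteq\Lambda\}=\{x:\mathfrak px\mathfrak p\subseteq\mathfrak p\}=\{x:x\mathfrak p\subseteq\Lambda\}
\]
strictly contains $\Lambda$. So neither $\mathfrak p\mathfrak p^*$ nor $\mathfrak p^*\mathfrak p$ equals $\mathfrak p$, and $\mathfrak p$ is invertible. The ideal $\bigcap_j\mathfrak p^j$ is preserved by $\mathfrak p^*$, so it is zero. Thus $\mathfrak p$ contains no non-zero idempotent, and $\mathfrak p=J(\Lambda)$. Lifting matrix units gives $\Lambda=M_t(D')$, with $D'$ a complete Noetherian scalar local ring whose radical is invertible. That radical is free of rank one on each side, so $D'$ is a discrete valuation ring.
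\end{proof}

\subsection{Stable primes}

Let $P$ be a prime of $S_G$, and $K$ a closed normal subgroup. For a $G$-invariant ideal $I$ of $S_K$, both $IS_G$ and $S_GI$ are the closure of $\sum_gIg$. So $P_K$ is $G$-prime, and is the intersection of a finite $G$-orbit of primes. We say that $K$ \emph{controls} $P$ if $P=P_KS_G$.

For $V$ open and normal, let $B_V$ be the semisimple quotient ring of $S_V/P_V$. The regular elements of $S_V/P_V$ form an Ore set in $(S_V/P_V)*(G/V)$ which misses the image of $P$, and the localisation $B_V*(G/V)$ is artinian. Hence $B_V\subseteq B_G$, and $B_G$ is a simple factor ring of $B_V*(G/V)$.

\begin{defn}
$P$ is \emph{stable} if $P_V$ is prime for every open normal subgroup $V$. (Compare the non-splitting primes of \cite[\S5]{A2}.)
\end{defn}

\begin{lem}\label{stable}
$ $
\begin{enumerate}[label=(\roman*),noitemsep]
\item There exist a small open normal subgroup $U$ and a stable prime $P'$ of $S_U$ with $P_U=\bigcap_ggP'g^{-1}$.
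\item If $G$ is small and $P$ is stable, then $P_K$ is prime for every closed normal subgroup $K$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $P_V$ has $t$ minimal primes, each of Goldie rank $\rho$, then $t\rho$ is at most the Goldie rank of $P$, because $B_V\subseteq B_G$. Choose $U$ open and normal so that $\rho$ is least, and let $P'$ be minimal over $P_U$. Let $U'\leq U$ be open and normal in $G$. The minimal primes of $P'_{U'}$ are minimal over $P_{U'}$, so the same inequality for $P'$ shows that $P'_{U'}$ is prime of rank $\rho$. In particular we may take $U$ small.

Any open normal subgroup $V$ of $U$ contains such a $U'$. The quotient rings attached to $P'$ satisfy $B_{U'}\subseteq B_V\subseteq B_U$, and the outer two are simple of rank $\rho$. Hence $B_V$ is simple.

(ii) The kernel $V$ of the action of $G$ on the minimal primes of $P_K$ contains $K$ and has finite index, so it is open \cite[Theorem 1.17]{DDMS}. As $P_V$ is prime, $P_K$ is $V$-prime, and hence prime.
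\end{proof}

\section{Controlling prime ideals}\label{control}

Until the proof of Theorem \ref{B}, let $G$ be small and $P$ a stable prime of $S_G$. Write $B_n=B_{G_n}$, and let $\tau:S_G\to B_0$ be the natural map.

\subsection{Inner automorphisms}

The following is a case of the theory of finite crossed products \cite{LP}, \cite[\S16]{Pa}.

\begin{lem}\label{inner}
Let $U\leq V$ be open normal subgroups of $G$, and let $V_{\rm inn}$ consist of those elements of $V$ which act on $B_U$ as inner automorphisms.
\begin{enumerate}[label=(\roman*),noitemsep]
\item $P_V$ is closed under taking components with respect to $V_{\rm inn}$.
\item If $V_{\rm inn}=V$, then $\tau(ghg^{-1}h^{-1})\in B_U$ for all $g,h\in V$.
\item If $|V:U|=p$, then $B_V$ is free over $B_U$ of rank $1$ or $p$.
\end{enumerate}
\end{lem}

\begin{proof}
As a $B_U$-bimodule, $B_U*(V/U)$ is the direct sum of the simple bimodules $B_Ug$. Its isotypic components correspond to the cosets of $V_{\rm inn}$. Every ideal is the sum of its intersections with these components. This proves (i), and shows that the crossed product is simple if $V_{\rm inn}=U$.

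Suppose $V_{\rm inn}=V$, and let $Z$ be the centre of $B_U$. Write each coset representative as $g=a_gz_g$, where $a_g\in B_U^\times$ and $z_g$ centralises $B_U$. The $z_g$ span a twisted group algebra $E$ of $V/U$ over $Z$, and $B_U*(V/U)=B_U\otimes_ZE$. So $B_V=B_U\otimes_ZL$ for a simple factor ring $L$ of $E$.

The multiplicative group of the perfect closure $Z'$ of $Z$ is uniquely $p$-divisible, so $E\otimes_ZZ'$ is the ordinary group algebra of the $p$-group $V/U$. Its augmentation ideal is nilpotent, so $L$ embeds in $Z'$. Thus $L$ is a purely inseparable field extension of $Z$, and the images of the $z_g$ are central in $B_V$. This proves (ii), and the remaining case of (iii).
\end{proof}

Next we extend Ardakov's controller subgroup theorem \cite{A1} to our rings.

\begin{lem}\label{limit}
Let $V_1,V_2,\dots$ be open normal subgroups with intersection $H$. Suppose that a right ideal $I$ of $S_G$ is closed under taking components with respect to each $V_n$. Then $I=(I\cap S_H)S_G$.
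\end{lem}

\begin{proof}
Taking finite intersections, we may assume the $V_n$ decrease. Choose a continuous map $s:G\to G$, constant on cosets of $H$, with $s(g)\in Hg$. Let $E:S_G\to S_H$ be induced by $g\mapsto gs(g)^{-1}$. For each coset $C$ of $V_n$ choose $s_C\in s(C)$. The step functions with value $s_C$ on $C$ converge uniformly to $s$ as $n\to\infty$. Hence
\[
E(x)=\lim_n\sum_Cx_Cs_C^{-1},\qquad x=\lim_n\sum_CE(x_C)s_C.
\]
Right ideals are closed. So the first formula gives $E(I)\subseteq I\cap S_H$, and the second then gives the result.
\end{proof}

\begin{propn}\label{H}
Let $H_n$ be the group of elements of $G$ acting on $B_n$ as inner automorphisms, and put $H=\bigcap_nH_n$. Then $H\cap G_k$ controls $P_{G_k}$ for every $k\geq0$, and $B_{[H,H]G_n}=B_n$ for every $n$.
\end{propn}

\begin{proof}
Each $H_n$ is normal and contains $G_n$. By Lemma \ref{inner}(i), $P$ is closed under taking components with respect to $H_n$. So the same holds for $P_{G_k}$ and $H_n\cap G_k$, and Lemma \ref{limit} gives the first claim.

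The open subgroup $[H,H]G_n$ is generated by $G_n$ and commutators of elements of $H_n$. By Lemma \ref{inner}(ii) it maps into $B_n$, which gives the second claim.
\end{proof}

\subsection{A Jacobian inequality}

The subgroups between $G_{n+1}$ and $G_n$ are normal in $G$. So Lemma \ref{inner}(iii) shows that $B_n$ is free over $B_{n+1}$, of rank a power of $p$.

\begin{propn}\label{jacobian}
If $[B_n:B_{n+1}]=p^e$, then $\dim S_G/P\leq\dim R+e$.
\end{propn}

\begin{proof}
The ring $S_G/P$ is a finite extension of $S_{G_n}/P_{G_n}$, so they have the same dimension. The argument is the same for all $n$, and we take $n=0$. Put $A=S_G/P$ and $d=\dim A$.

\textbf{Step 1.} Let $U_j=\langle G_1,g_1,\dots,g_j\rangle$ for $0\leq j\leq r$. By Lemma \ref{inner}(iii), the set $\mathcal J$ of indices with $B_{U_j}=B_{U_{j-1}}$ has $r-e$ elements. For $j\in\mathcal J$, writing $\tau(g_j)$ as a left fraction gives
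\[
f_j=c_jg_j-c_j'\in P,\qquad c_j,c_j'\in S_{U_{j-1}},
\]
where $a_j=\tau(c_jg_j)$ is regular in $A$.

\textbf{Step 2.} Fix $m\geq2$, and an open normal subgroup $V$ with $V-1\subseteq\omega^m$. The rule $x\mapsto\sum_C\tau(x_C)\otimes C$, summed over the cosets of $V$, induces a ring homomorphism
\[
\Delta:S_G\longrightarrow A\otimes_{\F_p}\Omega/\omega^m=\bigoplus_{|\alpha|<m}A\otimes b^\alpha.
\]
We have $\Delta(a)=\tau(a)\otimes1$ for $a\in R$, and $\Delta(b_i)=\tau(b_i)\otimes1+\tau(g_i)\otimes b_i$. Therefore $\Delta(W_{2m})\subseteq W_mA\otimes\Omega/\omega^m$.

Order the monomials $b^\alpha$ by degree and then lexicographically, with $b_r<\dots<b_1$. Modulo $\omega^2$, an element of $g_1^{\lambda_1}\cdots g_r^{\lambda_r}G_1$ equals $1+\sum\lambda_ib_i$. So in $\Delta(f_j)$ the constant term and the coefficients of $b_i$ for $i>j$ vanish, while the coefficient of $b_j$ is $a_j$.

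Take $\alpha\in\mathbb N^{\mathcal J}$ with $|\alpha|<m$, and form the ordered products $f^\alpha$ and $a^\alpha$. As $\gr\Omega$ is commutative,
\[
\Delta(xf^\alpha)=\tau(x)a^\alpha\otimes b^\alpha+(\text{terms with larger monomials})
\]
for all $x\in S_G$. Counting the length of the image of $\Delta$ modulo $W_mA$, one monomial at a time, we obtain
\begin{equation}\label{count}
\ell(S_G/W_{2m})\ \geq\sum_{\alpha\in\mathbb N^{\mathcal J},\,|\alpha|<m}\ell\big((Aa^\alpha+W_mA)/W_mA\big).
\end{equation}

\textbf{Step 3.} The module $A/Aa^\alpha$ has a filtration with $|\alpha|$ factors, each isomorphic to some $A/Aa_j$. The function $M\mapsto\ell(M/W_mM)$ is subadditive. So by Properties \ref{dim} there are constants $c,c'>0$ such that, for large $m$, the summand in \eqref{count} is at least $cm^d-c'|\alpha|m^{d-1}$.

For a fixed small $\varepsilon>0$, this is at least $cm^d/2$ whenever $|\alpha|\leq\varepsilon m$. So the right side of \eqref{count} is bounded below by a positive multiple of $m^{d+r-e}$. The left side is $O(m^{\dim R+r})$. Hence $d\leq\dim R+e$.
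\end{proof}

\textit{Proof of Theorem \ref{B}.} We may replace $R$ by $R/(P\cap R)$. Take $U$ and $P'$ from Lemma \ref{stable}, and apply Proposition \ref{H} to $P'$ to get $H$. The rings $S_G/P$, $S_U/P_U$ and $S_U/P'$ have the same dimension $d$. Propositions \ref{jacobian} and \ref{H} give
\[
p^{n(d-\dim R)}\leq[B_0:B_n]\leq|U:[H,H]U^{p^n}|=O\big(p^{n(\dim G-\dim[H,H])}\big).
\]
Letting $n\to\infty$ proves the inequality.

If $\mathfrak g$ is simple, then either $[H,H]$ is open or $H=1$. In the second case $P'$ is extended from $R$, so $P_U=(P\cap R)S_U$, and $P$ is minimal over $P_US_G$ by \cite[Theorem 16.2]{Pa}.\qed

\section{Finiteness over the base}\label{finite}

From now on $R=\O$, and $T_K=Q^+[[K]]$. The element $\pi$ is regular and normal in $S_K$. So the primes of $T_K$ correspond to the primes of $S_K$ not containing $\pi$, with the same quotient rings, and we use the same notation for both. In this section $G$ is small, so $S_G/\pi S_G=\kappa[[G]]$ with trivial action.

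\subsection{Multiplicities}

Fix $d\geq0$, and let $\omega_n$ be the augmentation ideal of $\kappa[[G_n]]$. For a finitely generated $\kappa[[G_n]]$-module $E$ of dimension at most $d$, put
\[
\mu_n(E)=\lim_{j\to\infty}\frac{d!\,\ell(E/\omega_n^jE)}{j^d}.
\]
A \emph{lattice} in a finitely generated $T_{G_n}$-module $M$ is a finitely generated $S_{G_n}$-submodule $L$ with $L[\pi^{-1}]=M$. We set $\dim_QM=\dim L/\pi L$ and, when this is at most $d$, $\mu_n(M)=\mu_n(L/\pi L)$.

These numbers do not depend on $L$. It is enough to compare lattices with $\pi L\subseteq L'\subseteq L$. The kernel and cokernel of $L'/\pi L'\to L/\pi L$ then differ only by conjugation by $\pi$. Using intersections and images of lattices, we see that $\mu_n$ is additive.

If $q=p^n$, then $\omega_0^{q(j+r)}\subseteq\omega_n^j\kappa[[G]]\subseteq\omega_0^{qj}$. Hence, for a $T_G$-module $M$,
\begin{equation}\label{scale}
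\mu_n(M)=p^{nd}\mu_0(M).
\end{equation}

\subsection{Submodules generated over small subgroups}

Linearly independent power series over a finite field stay independent over $p^n$-th powers, once $n$ is large. We need a version of this for modules. The device of modifying a filtration or lattice to discard submodules of small dimension is familiar from Langton \cite{La} and Bj\"ork \cite{Bj}.

\begin{lem}\label{residue}
Let $E$ be a finitely generated $\kappa[[G]]$-module whose non-zero submodules all have dimension $d$. Let $C\subseteq E$ be a $\kappa$-submodule of finite length. Then $\mu_n(\kappa[[G_n]]C)\geq\ell(C)$ for all large $n$.
\end{lem}

\begin{proof}
This is clear if $d=0$ or $C=0$, so assume otherwise.

\textbf{Step 1.} Given a good filtration $F$ on $E$, let $t_F$ be the largest graded submodule of $\gr_FE$ of dimension less than $d$. We claim that $F$ can be chosen with $\gr C\cap t_F=0$.

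Define a good filtration $F'$ by letting $F'_{j+1}\subseteq F_j$ be the preimage of the degree $j$ part of $t_F$. Iterating gives an increasing sequence of good filtrations $F^{(k)}$. For each $k$ we have $\ell(F^{(k)}_j/F_j)=O(j^{d-2})$.

If the claim fails for every $F^{(k)}$, then the filtration induced on $C$ increases at every step. Since $C$ has finite length, some non-zero $x\in C$ then has degree tending to infinity with $k$. The filtration induced by $F$ on $\kappa[[G]]x$ is good, so there is $a$ with
\[
\kappa[[G]]x\cap F_{a+j}\subseteq\omega_0^{j+1}x\quad\text{for all }j\geq0.
\]
Choose $k$ with $x\in F^{(k)}_a$. Then $\omega_0^jx/\omega_0^{j+1}x$ is a subquotient of $F^{(k)}_{a+j}/F_{a+j}$. So $\kappa[[G]]x$ has dimension less than $d$, a contradiction.

\textbf{Step 2.} Now $\gr C$ embeds in $Y=\gr_FE/t_F$, a graded $\kappa[X]$-module with no non-zero graded submodule of dimension less than $d$. Write $\kappa=M_s(D_0)$ with $D_0$ a division ring. By prime avoidance, there are a finite field $\F$ and linear forms $y_1,\dots,y_d\in\F[X]$ such that $Y'=Y\otimes_{\F_p}\F$ is finitely generated over the Noetherian domain $D_0[y_1,\dots,y_d]$.

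The kernel of the map from $Y'$ to its double dual over this domain is graded and torsion, so has dimension less than $d$. It is preserved by the $X_i$ and by the matrix units of $\kappa$, which commute with $D_0[y]$. Hence it is zero, and $Y'$ embeds in a free $D_0[y]$-module of finite rank.

For large $q=p^n$, all coordinates of elements of $\gr C\otimes\F$ are polynomials of degree less than $q$. So the multiplication map
\[
\F_p[y_1^q,\dots,y_d^q]\otimes_{\F_p}(\gr C\otimes\F)\longrightarrow Y'
\]
is injective. Its image lies in $(\F_p[X_1^q,\dots,X_r^q]\gr C)\otimes\F$.

\textbf{Step 3.} Put $L=\kappa[[G_n]]C$, and choose $a$ with $C\subseteq F_a$. The symbol of $g_i^q-1$ is $X_i^q$, so $\gr L$ contains $\F_p[X_1^q,\dots,X_r^q]\gr C$. Also $\omega_n^jL\subseteq F_{a+qj}$. By Step 2,
\[
\ell(L/\omega_n^jL)\geq\ell\big(L/(L\cap F_{a+qj})\big)\geq\ell(C)\,j^d/d!-O(j^{d-1}).\qedhere
\]
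\end{proof}

\begin{lem}\label{spread}
Let $M$ be a finitely generated $T_G$-module whose non-zero submodules all have $\dim_Q=d$. Let $C\subseteq M$ be a $Q$-submodule of finite length. Then $\mu_n(T_{G_n}C)\geq\ell(C)$ for all large $n$.
\end{lem}

\begin{proof}
Choose a lattice $L\subseteq M$. Let $\widetilde L/L$ be the sum of all finitely generated $S_G$-submodules of $M/L$ of dimension less than $d$. Then $M/\widetilde L$ has no non-zero submodule of dimension less than $d$. So every non-zero finitely generated submodule of $\widetilde L/\pi\widetilde L$ has dimension exactly $d$.

We claim that $\bigcap_j\pi^j\widetilde L=0$. Let $x$ lie in the intersection, and put $L'=S_Gx$. The finitely generated module $T_Gx\cap L$ lies in some $\pi^{-j}L'$. So $\pi^{-j-1}L'/\pi^{-j}L'$ is a quotient of $(\pi^{-j-1}L'+L)/L\subseteq\widetilde L/L$. Thus $\dim_QT_Gx<d$, and $x=0$.

By Lemma \ref{lattice}, $C_0=C\cap\widetilde L$ is finitely generated over $\O$. Hence $\overline C=C_0/\pi C_0$ has length $\ell(C)$, and it embeds in $\widetilde L/\pi\widetilde L$. The reduction of the lattice $S_{G_n}C_0\subseteq T_{G_n}C$ maps onto $\kappa[[G_n]]\overline C$. Now apply Lemma \ref{residue} to $E=\kappa[[G]]\overline C$.
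\end{proof}

\subsection{The intersection of the quotient rings}

\begin{thm}\label{constants}
Let $P$ be a stable prime of $T_G$, and $A=T_G/P$. Then $A\cap\bigcap_nB_n$ has finite length over $Q$. In particular, if $H$ is as in Proposition \ref{H}, then $T_{[H,H]}/P_{[H,H]}$ has finite length over $Q$.
\end{thm}

\begin{proof}
Put $d=\dim_QA$ and $A_n=T_{G_n}/P_{G_n}$. By additivity, $\mu_n(A_n/A_nc)=0$ for every regular $c$, so $\mu_n$ vanishes on finitely generated torsion $A_n$-modules. Since $A_n$ is prime, every finitely generated $A_n$-module $M$ therefore satisfies
\begin{equation}\label{rank}
\mu_n(M)=\operatorname{rank}_{A_n}(M)\,\mu_n(A_n),
\end{equation}
where $A_n$ itself has rank $1$. Taking $n=0$, we see that every non-zero left ideal of $A$ has $\dim_Q=d$.

The element $\pi$ is regular in the image of $S_G$ in $A$, so this image has dimension at least $d+1$. As $\dim\O=1$, Proposition \ref{jacobian} gives $[B_0:B_n]\geq p^{nd}$. By \eqref{scale} and \eqref{rank},
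\[
p^{nd}\mu_0(A)=\mu_n(A)=[B_0:B_n]\,\mu_n(A_n).
\]
Hence $\mu_n(A_n)\leq\mu_0(A)$ for all $n$.

Let $C$ be a $Q$-submodule of $A\cap\bigcap_nB_n$ of finite length. Then $A_nC\subseteq B_n$ has rank at most $1$. For large $n$, Lemma \ref{spread} gives
\[
\ell(C)\leq\mu_n(A_nC)\leq\mu_n(A_n)\leq\mu_0(A).
\]
This bound is independent of $C$, which proves the first statement. The second follows from Proposition \ref{H}.
\end{proof}

\section{Central generators}\label{central}

\subsection{Reduced standard bases}

Standard bases in skew power series rings were studied by Woods \cite{W}. We use the uniqueness of a reduced standard basis in place of the classical argument with elements of minimal support. Monomials are ordered products.

\begin{propn}\label{division}
Let $\Lambda$ be a standard order with uniformiser $\varpi$ and residue ring $\kappa'$. Let $\mathcal T\supseteq\Lambda$ be a topological ring in which $\varpi$ is regular and normal. Let $h_1,\dots,h_m\in\mathcal T^\times$ normalise $\Lambda$ and commute with one another modulo $\Lambda^\times$, and put $x_i=h_i-1$. Suppose that $\mathcal T=\prod_\alpha\Lambda x^\alpha$ as a topological module, and that $\mathcal T/\varpi\mathcal T=\kappa'[[x_1,\dots,x_m]]$ with central variables. Then every ideal of $\mathcal T[\varpi^{-1}]$ is generated by finitely many central elements.
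\end{propn}

\begin{proof}
The $\varpi$-adic filtration of $\mathcal T$ is complete with Noetherian graded ring, so left ideals are $\varpi$-adically closed. Let $I$ be the intersection of the given ideal with $\mathcal T$, and $\overline I$ its image in $\kappa'[[x]]$. Note that $I\cap\varpi\mathcal T=\varpi I$.

Order the monomials by degree and then lexicographically. The \emph{initial term} of a series is the term with least monomial. For each $\alpha$, the initial coefficients at $x^\alpha$ of elements of $\overline I$ form, with $0$, an ideal of the simple ring $\kappa'$. Let $\mathcal L$ be the set of $\alpha$ for which this ideal is $\kappa'$. It is closed upwards in the coordinatewise order, so has finitely many minimal elements. Put
\[
V=\prod_{\beta\notin\mathcal L}\Lambda x^\beta.
\]
Successive cancellation of initial terms gives $\kappa'[[x]]=\overline I\oplus\overline V$. By completeness $\mathcal T=I+V$. A non-zero element of $I\cap V$ could be divided by $\varpi$ until its reduction was non-zero, so in fact $\mathcal T=I\oplus V$.

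The complement of $\mathcal L$ is closed downwards. By the binomial theorem, $V$ is therefore also the closed $\Lambda$-span of the $h^\beta$ with $\beta\notin\mathcal L$, and $h^\alpha\in x^\alpha+V$ for each minimal $\alpha\in\mathcal L$.

For such $\alpha$, let $f_\alpha$ be the unique element of $I\cap(h^\alpha+V)$. Its reduction has initial term $x^\alpha$, as no other exponent occurring in it lies in $\mathcal L$. So the left ideal $I'$ generated by the $f_\alpha$ also satisfies $\mathcal T=I'+V$, and $I'=I$.

Let $u$ be a unit of $\Lambda$ or one of the $h_i$. Conjugation by $u$ preserves $I$ and each $\Lambda h^\beta$, and hence preserves $V$. Write $uh^\alpha u^{-1}=ch^\alpha$ with $c\in\Lambda^\times$. By uniqueness, $uf_\alpha u^{-1}=cf_\alpha$. So $u$ commutes with $(h^\alpha)^{-1}f_\alpha$. These units generate a dense subring of $\mathcal T$, so the elements $(h^\alpha)^{-1}f_\alpha$ are central generators.
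\end{proof}

\subsection{Proof of the main result}

\textit{Proof of Theorem \ref{A}.} By Lemma \ref{stable}(i), we may assume that $G$ is small and $P$ is stable, provided that we find $U$ among the characteristic subgroups $G_k$.

\textbf{Step 1.} Take $H$ from Proposition \ref{H}, and let $N/[H,H]$ be the torsion subgroup of $H/[H,H]$. This is finite, and $N$ is closed and normal in $G$. By Theorem \ref{constants}, $T_N/P_N$ has finite length over $Q$.

Now replace $(G,H,N,P)$ by $(G_k,H\cap G_k,N\cap G_k,P_{G_k})$, for any $k$. After this replacement $H$ controls $P$, by Proposition \ref{H}, and (a) holds. The ring $T_N/P_N$ is prime by Lemma \ref{stable}(ii), applied in the original group, so (b) holds. The rings $T_{N\cap G_k}/P_{N\cap G_k}$ decrease with $k$. After one such replacement, we may therefore assume that they all equal the same ring $Q'$.

\textbf{Step 2.} Let $\O'$ be the image of $S_N$ in $Q'$. Each $\O'/\pi^b\O'$ has finite length, so is a factor ring of one of the finite-level skew group rings defining $S_N$. By completeness, $\O'$ is finitely generated over $\O$ on each side. Lemma \ref{maximal} gives a standard order $\Lambda$ with $\O'\subseteq\Lambda\subseteq\pi^{-a}\O'$ and $\pi^{2a+1}\in J(\Lambda)$.

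Take $b=3a+2$. For large $k$, the group $G_k$ acts trivially by conjugation on $\O'/\pi^b\O'$, and $N\cap G_k$ maps to $1$ there. For $g\in G_k$ and $\lambda\in\Lambda$ we then have
\[
g\lambda g^{-1}-\lambda\in\pi^{b-a-1}\O'\subseteq J(\Lambda).
\]
Make the replacement again with this $k$, keeping $\Lambda$. Now $G$ normalises $\Lambda$ and centralises $\kappa'=\Lambda/J(\Lambda)$, and $N$ maps into $1+J(\Lambda)$.

\textbf{Step 3.} Lift a basis of $H/N$ to $h_1,\dots,h_m\in H$, and put $x_i=h_i-1$. Then $S_H=\prod_\alpha S_Nx^\alpha$. So $T_H/P_NT_H$ consists of the series $\sum c_\alpha x^\alpha$ with bounded coefficients in $Q'$, and multiplication is continuous on bounded sets.

The subset $\mathcal T=\prod_\alpha\Lambda x^\alpha$ is the closure of the subring generated by $\Lambda$ and $H$, so is a subring. It is normalised by a uniformiser $\varpi$ of $\Lambda$, and $\mathcal T[\varpi^{-1}]=T_H/P_NT_H$. By Step 2, $\mathcal T/\varpi\mathcal T=\kappa'[[x_1,\dots,x_m]]$ with central variables. Proposition \ref{division} shows that $P_H/P_NT_H$ is generated by finitely many central elements. As $P=P_HT_G$, this proves (c).\qed

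\textit{Proof of the Corollary.} (a) If $H=1$, then $P'=0$ and $P$ is minimal. Otherwise $H$ is open, and so is $N\supseteq[H,H]$. Then $T_U/P'$ has finite length over $Q$, and hence so does $T_G/P$.

(b) We may take $G$ small. Then $T_G$ is prime, because $\gr_WS_G$ is. Let $P$ be any prime, and apply Theorem \ref{A}. The simple $Q$-bimodules $Qg$, for $g\in N$, all embed in $T_N/P'_N$, so they fall into finitely many isomorphism classes. Thus a subgroup of finite index in $N$ acts by inner automorphisms. Since $U$ is torsion-free, $N=1$. Then $H$ is an abelian normal subgroup, so $H=1$. Hence $P$ is minimal, and $P=0$.\qed

\subsection{An outer action}

\textit{Proof of Theorem \ref{C}.} Let $A=\F_p(u)[[t]]$, with the continuous automorphism $\varphi$ given by $\varphi(t)=t$ and $\varphi(u)=(1+t)u$. Set
\[
D=\varprojlim_j\,(A/t^jA)((v;\varphi)),\qquad Q=D[t^{-1}].
\]
Then $D$ is a complete discrete valuation ring, with central uniformiser $t$ and residue field $\F_p(u)((v))$. Its elements are series $\sum_{n\in\Z}a_nv^n$ with $a_n\in A$.

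\textbf{Step 1.} Let $\lambda=(\lambda_f)$ be a family of $p$-adic integers tending to $0$, indexed by the monic irreducible polynomials $f\in\F_p[u]$. Define
\[
\Psi_\lambda(z)=\prod_f\Big(\frac{f(u+uz)}{f(u)}\Big)^{\lambda_f}\in1+z\F_p(u)[[z]],
\]
\[
\sigma_\lambda\Big(\sum a_nv^n\Big)=\sum a_n\,\Psi_\lambda\big((1+t)^n-1\big)\,v^n.
\]
If $\lambda$ has integer entries and finite support, then $\sigma_\lambda(x)=h^{-1}xh$, where $h=\prod f^{\lambda_f}$. For each power $q$ of $p$, the map $\sigma_\lambda$ modulo $t^q$ depends only on $\lambda$ modulo $q$. It follows that every $\sigma_\lambda$ is an automorphism, and that $\lambda\mapsto\sigma_\lambda$ is a homomorphism.

\textbf{Step 2.} We show that $\lambda$ has finite support if $\sigma_\lambda$ is inner. Suppose $\sigma_\lambda(x)=y^{-1}xy$. Then $y$ commutes with $u$, so $y\in A[t^{-1}]$, and we may take $y\in A^\times$. Evaluating at $v$ gives $\varphi(y)/y=\Psi_\lambda(t)$.

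Fix $q$, and choose $h\in\F_p(u)^\times$ with $\operatorname{ord}_f(h)\equiv\lambda_f\pmod q$ for all $f$. Then $\varphi$ fixes $y/h$ modulo $t^q$. Write
\[
y/h=\sum_{j=0}^{q-1}u^jy_j,\qquad y_j\in\F_p(u^q)[[t]].
\]
Each $y_j$ is fixed by $\varphi$ modulo $t^q$, so $t^q$ divides $((1+t)^j-1)y_j$. Hence $t$ divides $y_j$ for $0<j<q$.

Thus $\overline y/h$ is a $q$-th power in $\F_p(u)$, and $\operatorname{ord}_f(\overline y)\equiv\lambda_f\pmod q$. As $q$ was arbitrary, $\lambda_f=\operatorname{ord}_f(\overline y)$ for all $f$, and $\lambda$ has finite support.

\textbf{Step 3.} Choose $\lambda$ and $\lambda'$ with disjoint infinite supports, so that exactly one entry of $\lambda$ is a unit. Let the generators $g,g'$ of $G=\Z_p^2$ act by $\sigma_\lambda,\sigma_{\lambda'}$. This action is continuous by Step 1, and every non-identity element is outer by Step 2.

The coefficient of $z$ in $\Psi_\lambda$ is a non-zero multiple of $uf'/f$ for one irreducible $f$, and so is non-zero. Therefore
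\[
\Psi_{\lambda'}=\sum_{k\geq0}c_k(\Psi_\lambda-1)^k\quad\text{for some }c_k\in\F_p(u).
\]
Substituting $z=(1+t)^n-1$ for each $n$, we see that the non-zero element $g'-\sum_kc_k(g-1)^k$ annihilates the natural $Q^+[[G]]$-module $Q$. So the annihilator of this module is a non-zero proper ideal.\qed

\subsection{Applications}\label{apps}

\begin{ex}
Let $\mathcal D$ be any complete discretely valued division ring of characteristic $p$, and let $Q$ be a closed division subring on which the valuation is non-trivial. Let $G\leq\mathcal D^\times$ be a compact $p$-adic Lie subgroup normalising $Q$. The congruence subgroups of $\mathcal D^\times$ meet $G$ in open subgroups. So conjugation is a continuous action, and the inclusions extend to a homomorphism $Q^+[[G]]\to\mathcal D$.

Its kernel is prime, so Theorem \ref{A} describes the power series relations that $G$ satisfies over $Q$. If $\mathfrak g$ is simple, there are only two possibilities. Either $Q$ and $G$ generate a division ring of finite dimension over $Q$, or $Q^+[[U]]$ embeds in $\mathcal D$ for some open subgroup $U$.
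\end{ex}

\begin{ex}
Let $k$ be a field of characteristic $p$. Hypothesis (H) holds for $k[[K]]$ with $K$ uniform, for iterated local skew power series rings over $k$ with commutative Noetherian graded ring, and for their factor rings. So Theorem \ref{B} applies to any continuous action on these rings.

For instance, let $G$ be uniform with $\mathfrak g$ simple, acting by conjugation on $R=k[[G]]$. Multiplication gives a surjection $R[[G]]\to R$. Its kernel is a non-minimal prime which meets $R$ in zero and has quotient of dimension $\dim R$. So the bound in Theorem \ref{B} is attained.

At the other extreme $R=k$, the same dichotomy specialises to the statement, asked about in \cite{AB}, that non-minimal primes of $k[[G]]$ have finite codimension.
\end{ex}

\end{document}
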